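\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[A large basin of attraction for gKdV solitons]{A large basin of attraction for solitons of the generalised Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q53}

\begin{abstract}
We prove an asymptotic stability theorem, with no hypothesis of closeness to a soliton, for the focusing equation $u_t+u_{xxx}=-(|u|^{p-1}u)_x$ when $p<5$ is near the $L^2$-critical power. Suppose that an $H^1$ solution has negative energy, and that its mass is at most $5/4$ times that of the soliton with the same ratio of energy to mass. Then it converges to a single soliton, apart from a remainder which is left behind. The main tool is a monotonicity formula for the focusing equation, obtained from an exact identity for a nonlinear function of the cumulative mass and energy. It rules out breathers throughout this range.
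\end{abstract}

\maketitle

\section{Introduction}

We study real-valued solutions of the generalised Korteweg-de Vries (gKdV) equation
\begin{equation}\label{gkdv}
\partial_t u+\partial_{xxx}u=\mu\,\partial_x(|u|^{p-1}u)
\end{equation}
in the focusing case $\mu<0$. The flow preserves the mass and the energy
$$M(u):=\int_\R u^2\,dx,\qquad E(u):=\int_\R \frac12u_x^2+\frac{\mu}{p+1}|u|^{p+1}\,dx,$$
and commutes with the scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda^3t,\lambda x)$. Let $Q$ be the positive even decaying solution of $Q''-\mu Q^p=Q$. The \emph{solitons} are the solutions $\pm Q_c(x-ct-x_0)$, where $c>0$ and $Q_c(x):=c^{1/(p-1)}Q(\sqrt c\,x)$. They obey
\begin{equation}\label{sol}
M(Q_c)=c^{\frac{5-p}{2(p-1)}}M(Q),\qquad 2E(Q_c)=-\kappa c\,M(Q_c),\qquad \kappa:=\frac{5-p}{p+3}.
\end{equation}
In the subcritical range $p<5$, a function $u$ of negative energy therefore has the same ratio $E/M$ as the soliton of speed
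$$c(u):=\frac{2|E(u)|}{\kappa M(u)}.$$
We define its \emph{relative mass} to be
$$\mathcal M(u):=M(u)/M(Q_{c(u)}).$$
This number is conserved and scale invariant. Solitons minimise the energy at fixed mass \cite{weinstein}, so $\mathcal M\geq1$, with equality exactly for solitons. A train of $n$ distant solitons of equal speed has $\mathcal M\approx n$.

\subsection{Asymptotic stability}

The soliton resolution conjecture predicts that the part of a solution which travels to the right eventually breaks up into solitons. For the integrable powers $p=2,3$ this question can be studied by inverse scattering (see e.g. \cite{es}), and for $p=3$ one must also allow breathers. For other powers, the convergence theorems that we know of in the literature are perturbative. Pego and Weinstein \cite{pw} and Martel and Merle \cite{mm-sub}, \cite{mm-gen} treat data in a sufficiently small neighbourhood of a soliton, which in the energy space amounts to assuming that $\mathcal M-1$ is sufficiently small depending on $p$. See also \cite{mmt} for separated sums of solitons, and \cite{tao-quartic}, \cite{km} for the radiation when $p=4$.

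Our main result replaces the smallness assumption by an explicit condition, for all powers sufficiently close to $5$.

\begin{theorem}[Large basin of attraction]\label{main}
There is a $p_0\in(4,5)$ with the following property. Let $p_0<p<5$ and $\mu<0$, and let $u$ be the solution of \eqref{gkdv} with data $u_0\in H^1(\R)$ such that
\begin{equation}\label{hyp}
E(u_0)<0,\qquad \mathcal M(u_0)\leq\frac54.
\end{equation}
Then there exist a sign, a speed $c_+\geq c(u_0)$, and a function $x(t)$ with $x(t)/t\to c_+$, such that
$$\lim_{t\to+\infty}\|u(t)\mp Q_{c_+}(\cdot-x(t))\|_{L^2\cap L^\infty(\{x>c_+t/2\})}=0.$$
In particular $u(t,\cdot+x(t))$ converges weakly in $H^1(\R)$ to $\pm Q_{c_+}$.
\end{theorem}

If $E_{\min}(M)<0$ denotes the least energy at mass $M$, then \eqref{hyp} reads
$$E(u_0)\leq(4/5)^{\frac{2(p-1)}{5-p}}E_{\min}(M(u_0)).$$
So only an exponentially small fraction of the interval $[E_{\min},0)$ of negative energies is excluded. The data need not resemble any soliton. For instance, any fixed $u_0\in H^1$ which has negative energy for the critical equation, and less than $5/4$ of the critical ground state mass, obeys \eqref{hyp} once $p$ is close enough to $5$. No spatial decay or sign condition is imposed.

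\subsection{Monotonicity and rigidity}

Call a solution $u\in C^0_tH^1_x(\R\times\R)$ \emph{localised} if there are a constant $C$ and a function $x(t)$ such that
$$\int_{|x-x(t)|>r}u(t,x)^2\,dx\leq Ce^{-r/C}\qquad(t\in\R,\ r>0).$$
Solitons are localised, and so are the breathers of the case $p=3$. A central part of soliton resolution is the following statement.

\begin{conjecture}[No breathers]\label{conj}
For $3<p<5$, every localised solution of negative energy is a soliton.
\end{conjecture}

For the defocusing equation, Tao \cite{tao} excluded strongly localised solutions by showing that the centre of energy always moves to the left of the centre of mass. This monotonicity formula was developed in \cite{ks}, and it underlies the large data scattering theorems of Dodson \cite{dodson} and of Farah, Linares, Pastor and Visciglia \cite{flpv}. In the focusing case the formula can fail even below the ground state \cite{foc}. For $p=5$, Zhang, Liu and Li \cite{zll} recently found a substitute which is valid up to the ground state mass, and thereby proved the focusing scattering conjecture of \cite{tao}; see also \cite{near}, which reaches slightly beyond that mass. Negative energy solutions lie on the other side of this threshold, and for $p<5$ we need a formula which tolerates a definite excess of mass. It yields the following case of Conjecture \ref{conj}, from which Theorem \ref{main} will follow.

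\begin{theorem}[Rigidity]\label{rigid}
Let $p_0<p<5$. Every localised solution of \eqref{gkdv} with $E(u)<0$ and $\mathcal M(u)\leq 5/4$ is a soliton.
\end{theorem}

We use the mass $m$ to the left of a point as a coordinate, as in Benguria and Loss \cite{bl}, and let $e$ be the energy to the left of that point, suitably normalised. Our functional is built from the square root of
$$e\sin\theta+\tfrac14u^4\cos\theta,\qquad \theta\approx M/2-m.$$
The idea of using a nonlinear function of the cumulative mass and energy, and the relevance of a square root, are due to \cite{zll}. Our weight is different from theirs, and its time derivative obeys a short exact identity (Lemma \ref{identity}). This identity is a sum of squares, apart from terms that can be absorbed and one term containing a factor $5-p$. That term matters only for nearly solitonic profiles at very small scales, where we control it by an explicit one-dimensional inequality. This handles every $\mathcal M$ which is bounded away from $1$. For $\mathcal M$ near $1$ we run the argument of Martel and Merle \cite{mm-liouville} uniformly in $p$. The deduction of Theorem \ref{main} from Theorem \ref{rigid} also follows their scheme \cite{mm-sub}.

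\begin{remark}
These results fall short of Conjecture \ref{conj}. The exponent $p_0$ comes from a compactness argument, so we cannot include $p=4$. We also do not expect $5/4$ to be sharp. The natural limit for a theorem about a single soliton is $2$, in view of pairs of solitons with nearly equal speeds.
\end{remark}

\section{Notation and basic estimates}

We write $\eps:=5-p$, and always assume that $\eps>0$ is sufficiently small. We use $A\lesssim B$ and $A=O(B)$ for bounds with absolute constants, and $o(1)$ for a quantity which tends to zero with $\eps$, uniformly in everything else. Multiplying $u$ by a constant, we normalise
$$\mu=-\frac{p+1}8,\qquad\hbox{so that}\qquad 2E(u)=\|u_x\|_2^2-\frac14P(u),\quad P(u):=\int_\R|u|^{p+1}.$$
The ground state for $p=5$ is then $Q_*(x):=(2/\cosh 2x)^{1/2}$, which has mass $\pi$. Thus $M(Q)=\pi+o(1)$. By \eqref{sol} and the minimising property of solitons,
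\begin{equation}\label{coer}
2E(v)+\kappa M(v)>0\qquad\hbox{whenever }0<M(v)<M(Q).
\end{equation}

The nonlinearity is $C^4$, and we use the standard Cauchy theory of \cite{kpv} (see \cite{mm-gen} for general nonlinearities). Solutions with $H^1$ data are global and bounded in $H^1$, they depend continuously on the data, and $H^3$ regularity persists. The flow is also sequentially continuous for the weak topology of $H^1$, since weak limits remain in the uniqueness class of \cite{kpv}. For smooth bounded weights with bounded derivatives one has Kato's identity
\begin{equation}\label{kato}
\partial_t\int u^2\varphi=\int\Big(-3u_x^2+\frac p4|u|^{p+1}\Big)\varphi_x+u^2(\varphi_t+\varphi_{xxx}).
\end{equation}

We need a version of the almost monotonicity of mass from \cite{mm-liouville}, \cite{merle} whose constants do not involve an upper bound for the $H^1$ norm. Put $\psi_L(x):=\frac2\pi\arctan e^{x/L}$, so that $|\psi_L''|\leq\psi_L'/L$ and $\psi_L'''\leq\psi_L'/L^2$.

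\begin{lemma}\label{massmono}
Let $u$ be an $H^1$ solution with $E(u)\leq0$ and $M(u)\leq4$. Suppose that at each time $P(u(t))\geq\sigma\geq\eps$, and some interval of length $R$ carries mass at least $3$. Then there exist $L=L(\sigma,R)$ and a $C^1$ function $X(t)$ such that this interval lies in $[X(t)-L,X(t)+L]$,
$$P(u(t))/20\leq\dot X(t)\lesssim 1+P(u(t)),$$
and the following holds. If $z(t)=X(t)/3+z_0$ and $|X-z|\geq r$ on $[t_1,t_2]$, then
\begin{equation}\label{am}
\int u(t_2)^2\psi_L(x-z(t_2))\,dx\leq\int u(t_1)^2\psi_L(x-z(t_1))\,dx+O(e^{-r/L}).
\end{equation}
\end{lemma}

\begin{proof}
Let $h\geq0$ be smooth and vanish on the given interval, so that its support carries mass at most $1$. Then
$$\int h^2u^6\leq\|hu^2\|_\infty^2\leq\Big(\|hu_x\|_2+\frac12\|h_xu\|_2\Big)^2.$$
Since $|u|^{p+1}\leq\eps^{-\eps}u^6+\eps^{p-1}u^2$, we obtain
\begin{equation}\label{wgn}
\frac p4\int h^2|u|^{p+1}\leq3\|hu_x\|_2^2+2\|h_xu\|_2^2+2\eps^3\|hu\|_2^2.
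\end{equation}
Fix a smooth even $h_0$ with values in $[0,1]$ which is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Let $\varphi$ be the odd primitive of $1-h_0^2$, so $|\varphi|\leq2$. For $L>3R$ define $X(t)$ by $\int u^2\varphi((x-X)/L)\,dx=0$. At any root the given interval lies in $[X-L,X+L]$, since otherwise the integral has modulus at least $3(1-R/L)-2>0$. So the root is unique and $C^1$ in $t$. By \eqref{kato}, by \eqref{wgn} with $h=h_0((x-X)/L)$, and by $E\leq0$,
$$\dot X\int(1-h^2)u^2\geq-3\|u_x\|_2^2+\frac p4P-O(L^{-2}+\eps^3)\geq\frac14P-O(L^{-2}+\eps^3).$$
For large $L$ this gives the lower bound for $\dot X$. The upper bound is immediate from \eqref{kato}.

Now use \eqref{kato} with the weight $\psi_L(x-z)$, and \eqref{wgn} with $h\,(\psi_L')^{1/2}$ in place of $h$. As $\dot z\geq\sigma/60$, the terms $O(L^{-2}+\eps^3)\int u^2\psi_L'$ are absorbed, leaving
$$\partial_t\int u^2\psi_L(x-z)\leq\frac p4\int(1-h^2)|u|^{p+1}\psi_L'(x-z)\lesssim L^{-1}e^{-|X-z|/L}(\dot X-\dot z).$$
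Integrating gives \eqref{am}.
\end{proof}

\section{An identity in the mass coordinate}

Call a non-zero $u\in H^1$ \emph{admissible} if
$$2E(u)=-\kappa M(u),\qquad M:=M(u)\leq\tfrac54M(Q)+\eps.$$
Any function obeying \eqref{hyp} can be rescaled to an admissible one. By \eqref{coer} we have $M\geq M(Q)$. Set $q:=\frac{p-1}2=2-\frac\eps2$ and
$$\rho:=u^2,\qquad G:=\tfrac14\rho^q,\qquad \ell:=u_x/u,$$
$$m(x):=\int_{-\infty}^xu^2,\qquad e(x):=\int_{-\infty}^xu_x^2+\kappa u^2-\tfrac14|u|^{p+1}.$$
The function $e$ vanishes at both ends of the line. The map $x\mapsto m$ sends $\{u\neq0\}$ bijectively to an open subset of $(0,M)$ of full measure. In this section and the next we regard all quantities as functions of $m$, and a prime denotes $\partial_m=\rho^{-1}\partial_x$. Then $\rho\in H^1_0(0,M)$, $e$ is absolutely continuous, and
$$\rho'=2\ell,\qquad e'=\ell^2+\kappa-G,\qquad\int_0^M\ell^2\,dm=\|u_x\|_2^2.$$
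We introduce the constants
$$a:=(1+\sqrt\eps)^{1/2},\qquad\gamma:=\frac{\pi^2}{M^2}\geq\frac{16}{25}-o(1),\qquad\Lambda:=\Big(\int_0^M\rho^2\,dm\Big)^{1/2},$$
and the functions
$$s(m):=\sin\big(a(\tfrac M2-m)\big),\qquad\tau:=se-\tfrac14s'\rho^2,\qquad\delta(\rho):=\kappa+\tfrac14a^2\rho^2-G.$$
We write $\delta_\rho$ for $d\delta/d\rho$, and $m_*:=\min(m,M-m)$.

\begin{lemma}\label{basic}
For admissible $u$ we have $\Lambda\gtrsim\eps$ and
\begin{equation}\label{size}
\|u_x\|_2^2+\rho^2+|e|+\kappa\lesssim\Lambda^2,\qquad\gamma-o(1)\leq\Lambda^{-\eps/2}\leq1+o(1),
\end{equation}
\begin{equation}\label{delta}
\delta\geq\frac\kappa2,\quad\delta+\rho\delta_\rho\geq0,\quad\frac{\delta_\rho^2}{\delta}\leq\frac9{25}+o(1),\quad\rho\delta_\rho\leq\Big(\frac9{50}+o(1)\Big)\rho^2,
\end{equation}
\begin{equation}\label{tau}
\tau\geq\frac\kappa2|s|m_*+\frac{a\sin(aM/2)}{4\sin(am_*)}\rho^2.
\end{equation}
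Moreover $\rho^2\gtrsim\kappa$ when $|m-M/2|\leq1/10$. In particular $\tau>0$ on $(0,M)$, and $\rho^2+|se|\lesssim\tau$.
\end{lemma}

\begin{proof}
By H\"older's inequality, $4\|u_x\|_2^2+4\kappa M=P\leq M^{\eps/4}\Lambda^{2-\eps/2}$. So $\Lambda\gtrsim\eps$, whence $\Lambda^{-\eps/2}\leq1+o(1)$, and the first bound in \eqref{size} follows. Wirtinger's inequality $4\|u_x\|_2^2\geq\gamma\Lambda^2$ gives the remaining one.

If $\rho\leq\eps$, then $\delta=\kappa+O(\eps^2)$, $\delta_\rho=O(\eps)$ and $\delta_\rho\leq o(1)\rho$, which gives \eqref{delta}. If $\rho\geq\eps$, put $D:=a^2-\rho^{-\eps/2}$. By \eqref{size}, $\frac12\sqrt\eps\leq D\leq\frac9{25}+o(1)$. Since $\delta=\kappa+D\rho^2/4$ and $\delta_\rho=(1+o(1))D\rho/2$, we again get \eqref{delta}.

For $am<\pi$ we complete the square:
$$e'=\Big(\ell-\frac a2\rho\cot(am)\Big)^2+\Big(\frac a4\rho^2\cot(am)\Big)'+\delta.$$
As $\rho^2/m\to0$ at $m=0$, this gives $e\geq\frac\kappa2m+\frac a4\rho^2\cot(am)$. In the same way $-e\geq\frac\kappa2(M-m)+\frac a4\rho^2\cot(a(M-m))$ for $a(M-m)<\pi$. The first inequality gives \eqref{tau} for $m\leq M/2$, and the second gives it for $m\geq M/2$. Near $M/2$ both apply, and their sum gives $\rho^2\gtrsim\kappa$.
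\end{proof}

The density of our functional is
\begin{equation}\label{psi}
\Psi:=\frac{H-\frac12\sqrt a\,\rho}{s}=\frac{e-\frac{s'+a}{4s}\rho^2}{H+\frac12\sqrt a\,\rho},\qquad H:=\sqrt\tau.
\end{equation}
The quotient $(s'+a)/s$ is smooth on $[0,M]$, so there is no singularity at $m=M/2$, and Lemma \ref{basic} gives
\begin{equation}\label{psib}
|\Psi|\lesssim\Lambda^2/\sqrt\kappa.
\end{equation}
To describe its evolution we put
$$N:=\rho\ell-2e=uu_x-2e,\qquad w:=\frac{N^2}H,\qquad\xi:=\frac{sN}{2\tau},$$
$$Z:=H\Big(\frac NH\Big)',\qquad Y:=\xi\delta,\qquad j:=2\delta-\rho\delta_\rho=2\kappa-\frac\eps2G,$$
and
\begin{align}
\mathcal R&:=\frac12(Z+Y+j)^2+Z^2+\frac12Y^2+BN^2-Nj',\label{R}\\
B&:=\frac{a^2}4-\frac{(\delta+\rho\delta_\rho)s'}{4\tau}+\delta\Big(\frac{1+\xi}\rho\Big)^2-2\delta_\rho\frac{1+\xi}\rho.\label{B}
\end{align}

\begin{lemma}[Main identity]\label{identity}
Let $u$ be an admissible $H^3$ solution and let $\chi\in C_c^\infty((0,M))$. Then
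\begin{equation}\label{ident}
\partial_t\int_\R\chi(m)\Psi\,dx=\int_0^M\chi\frac{\mathcal R}H-\frac12\chi''w\ dm.
\end{equation}
\end{lemma}

\begin{proof}
We first work where $u\neq0$. Let $d:=\ell_x+qG$ and $V:=\ell^2+G+2d$, and let a dot denote $\partial_t+V\partial_x$. With $h:=u_{xx}-\mu|u|^{p-1}u=u(\ell^2+G+d)$, the local conservation laws read
$$\rho_t+(V\rho)_x=0,\qquad(u_x^2-\rho G)_t=(h^2-2u_xh_x)_x.$$
Using $(\ell^2+G)_x=2\ell d$, they give
$$\dot m=0,\qquad\dot\rho=-2\rho(\rho d'+\ell d),\qquad\dot e=\ell\dot\rho+\rho d^2.$$
Now $\Phi:=\Psi/\rho$ is a function of $m$ and $e/\rho^2$ only, and its derivative in the second variable is $\rho/2H$. Hence
\begin{equation}\label{phidot}
H\dot\Phi=\tfrac12d^2-Nd'-N\ell d/\rho.
\end{equation}
Next we differentiate in $m$. With $\zeta:=s\ell-\frac12s'\rho=2\tau(1+\xi)/\rho$, and using $s''=-a^2s$, we find
\begin{equation}\label{derivs}
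\begin{gathered}
d=N'+j,\qquad\tau'=\frac{2\ell\tau+N\zeta}\rho+s\delta,\\
\tau''=-a^2\tau+\frac{2\zeta N'+2s\ell(4\delta-j)}\rho.
\end{gathered}
\end{equation}
(For the last formula, differentiate $\tau'=s'(e-\rho\ell)+s(\ell^2+\delta)$ and use $\rho\ell'=N'+2\delta-a^2\rho^2/2$.) Since $w=N^2\tau^{-1/2}$ and $Z=N'-N\tau'/2\tau$, \eqref{phidot} and \eqref{derivs} yield
\begin{align*}
H\Big(\dot\Phi+\frac{w''}2\Big)
&=\frac32Z^2+NN'\Big(\frac{\tau'}{2\tau}-\frac\ell\rho\Big)-\frac{N^2\tau''}{4\tau}+N'j+\frac{j^2}2-\frac{N\ell j}\rho-Nj'\\
&=\frac32Z^2+N'(Y+j)+\frac{j^2}2+\frac{a^2N^2}4-\frac{N\ell}\rho\big(\xi(4\delta-j)+j\big)-Nj'.
\end{align*}
Into this we substitute, in turn,
\begin{equation}\label{nprime}
N'=Z+Y+\frac{N\ell}\rho+\frac{(1+\xi)N^2}{\rho^2},\qquad\frac{\xi\ell}\rho=N\Big(\frac{1+\xi}{\rho^2}+\frac{s'}{4\tau}\Big).
\end{equation}
The result is $\frac32Z^2+(Z+Y)(Y+j)+\frac12j^2-Nj'$ plus
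$$N^2\Big(\frac{a^2}4+\frac{(j-3\delta)s'}{4\tau}+\frac{(1+\xi)(\xi\delta+2j-3\delta)}{\rho^2}\Big),$$
and this is $\mathcal R$. In the original variables we have shown that
\begin{equation}\label{local}
(\chi\Psi)_t+\Big(\chi\,\big(V\Psi+\tfrac12w'\big)-\tfrac12\chi'w\Big)_x=\rho\Big(\chi\frac{\mathcal R}H-\frac12\chi''w\Big)
\end{equation}
on $\{u\neq0\}$.

It remains to check that the zeros of $u$ contribute nothing. Write $\equiv$ for equality modulo $\rho$ times a smooth function of $(m,e,u,u_x,u_{xx})$ on $\{\tau>0\}$. Then $\Psi\equiv e/H$ and $se\equiv\tau$, so
\begin{align*}
\rho H\big(V\Psi+\tfrac12w'\big)&\equiv(2uu_{xx}-u_x^2)e+N(uu_{xx}-u_x^2)-\frac{sN^2u_x^2}{4\tau}\\
&\equiv u^2u_xu_{xx}+u_x^2(e-uu_x)\Big(1-\frac{se}\tau\Big)\equiv0.
\end{align*}
Thus the flux in \eqref{local} extends to a compactly supported $H^1$ function of $x$. Almost everywhere on $\{u=0\}$ we have $u_x=u_{xx}=u_{xxx}=0$, hence $u_t=m_t=e_t=0$, and the left side of \eqref{local} vanishes. Integrating in $x$ gives \eqref{ident}.
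\end{proof}

\section{Proof of the monotonicity formula}

We would like to use the weight $\chi_0(m):=\sin(\pi m/M)$, for which $\chi_0''=-\gamma\chi_0$. The next proposition says that the right side of \eqref{ident} is then positive.

\begin{proposition}[Monotonicity]\label{mono}
For each $\eta>0$ there exist $c_\eta,\eps_\eta>0$ with the following property. Let $0<\eps<\eps_\eta$, let $u\in H^3$ be admissible with $M\geq\pi+\eta$, and let $\chi$ be continuous, with $0\leq\chi\leq\chi_0$ and $\chi=\chi_0$ on $[\eps,M-\eps]$. Then
\begin{equation}\label{pos}
\int_0^M\frac\chi H\Big(\mathcal R+\frac\gamma2N^2\Big)\,dm\geq c_\eta\eps^2\Lambda^3.
\end{equation}
\end{proposition}

The proof occupies the rest of this section.

\subsection{A pointwise bound}

By \eqref{B} and \eqref{delta},
$$B+\frac\gamma2\geq\frac14+\frac8{25}-\frac9{25}-o(1)-\frac{(\delta+\rho\delta_\rho)s'}{4\tau}.$$
The last term is favourable unless $s'>0$. Where $s'>0$ we have $m_*\leq\frac\pi8+o(1)$, $s'\leq\sin\frac\pi8+o(1)$ and $|s|\geq\cos\frac\pi8-o(1)$. There \eqref{delta} and \eqref{tau} give
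$$\frac{\rho\delta_\rho s'}{4\tau}\leq\frac9{50}\frac{\sin^2(\pi/8)}{\cos(\pi/8)}+o(1)\leq0.03,$$
while
$$\frac{\delta s'N^2}{4\tau}=\frac{s'}{2s}NY\leq\frac{Y^2}4+\Big(\frac{s'}{2s}\Big)^2N^2\leq\frac{Y^2}4+0.05N^2.$$
So everywhere
\begin{equation}\label{ptwise}
\mathcal R+\frac\gamma2N^2\geq\frac12(Z+Y+j)^2+Z^2+\frac{Y^2}4+\frac{N^2}{10}-Nj'.
\end{equation}
Also $j'=-\eps qG\ell/\rho$ and $H\gtrsim\rho$, so by \eqref{size}
\begin{equation}\label{jp}
(j')^2/H\lesssim\eps^2\rho^{1-\eps}\ell^2\lesssim\eps^2\Lambda(\rho/\Lambda)^{1/2}\ell^2.
\end{equation}

\subsection{Reduction to a quadratic form}

Suppose that Proposition \ref{mono} fails. Then there is a sequence of examples with $\eps\to0$ for which the left side of \eqref{pos} is at most $o(1)\eps^2\Lambda^3$. We pass to subsequences freely. By \eqref{ptwise} and \eqref{jp},
\begin{equation}\label{small}
\int_0^M\frac\chi H\big(Z^2+Y^2+j^2+N^2\big)\,dm\lesssim\eps^2\Lambda^3.
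\end{equation}
We may assume that $M$ converges to a limit in $[\pi+\eta,5\pi/4]$, that $\Lambda^{-\eps/2}\to b$, and, by \eqref{size}, that $\rho/\Lambda$ (extended by zero) converges uniformly to a function $\rho_*$ with $\int\rho_*^2=1$. We keep the letters $M,\gamma,s,\chi_0$ for the limits. Thus $s=\sin(M/2-m)$ and $16/25\leq\gamma\leq b\leq1$.

Let $I:=\{\rho_*>0\}$. On a compact subset of $I$, both $\rho$ and $H$ are comparable to $\Lambda$. So \eqref{small} shows that $N/(\eps\Lambda H)$ is bounded in $H^1_{\rm loc}(I)$, and in particular $\xi\to0$ locally uniformly. By \eqref{nprime}, \eqref{small} and $d=N'+j$, we get $d/\Lambda^2\to0$ in $L^2_{\rm loc}(I)$. Since $\rho\rho''=2(d-qG)$, the convergence of $\rho/\Lambda$ takes place in $C^1_{\rm loc}(I)$, and
$$\rho_*''+b\rho_*=0\quad\hbox{on }I.$$
Each component of $I$ therefore has length $\pi/\sqrt b\geq\pi$, so there is just one.

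We claim that $\Lambda\to\infty$. If not, we may take $\Lambda$ bounded, so that $b=1$. As $M\geq\pi+\eta$, there is a non-trivial compact interval $I'\subset(0,M)\setminus I$. On $I'$ we have $\rho/\Lambda\to0$ uniformly, and $N/\Lambda^2\to0$ in $L^2$ by \eqref{small}. Hence $e/\Lambda^2=(\rho\ell-N)/2\Lambda^2$ and $H/\Lambda$ tend to zero in $L^2(I')$. On the other hand
$$\frac j{\eps\Lambda^2}=\frac2{(p+3)\Lambda^2}-\frac G{2\Lambda^2}$$
stays above a positive constant on $I'$. This contradicts the bound for $\int\chi j^2/H$ in \eqref{small}, and proves the claim.

It follows that $j/(\eps\Lambda^2)\to j_*:=-b\rho_*^2/8$ in $C^1_{\rm loc}(I)$. Put
$$W:=\rho_*'s-\rho_*s',\qquad y:=\frac{W'}W=\frac{(1-b)\rho_*s}W,\qquad k:=\frac{(1-b)\rho_*s'}W.$$
Locally uniformly on $I$ we have $e/\Lambda^2\to\rho_*\rho_*'/4$ and $\delta/\Lambda^2\to(1-b)\rho_*^2/4$, and hence
$$\frac\tau{\Lambda^2}\to\frac{\rho_*W}4,\qquad\frac{s\delta}\tau\to y,\qquad B\to\frac14-\frac34k-\frac34(1-b).$$
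By \eqref{tau},
\begin{equation}\label{W}
W\geq\rho_*\sin(M/2)\geq\tfrac{10}{11}\rho_*.
\end{equation}
The endpoints of $I$ lie on opposite sides of $M/2$, so $W$ is positive there too. Thus $U:=\chi_0/\sqrt W$ is smooth on $\bar I$.

Write the limit of $N/(\eps\Lambda^2)$ as $\sqrt{\rho_*}\,\nu$. By \eqref{nprime}, the quantities $(Z+Y)/(\eps\Lambda^2)$ and $Y/(\eps\Lambda^2)$ converge weakly in $L^2_{\rm loc}(I)$ to $\sqrt{\rho_*}\,\nu'$ and $\frac12y\sqrt{\rho_*}\,\nu$. By \eqref{small},
\begin{equation}\label{nu}
\int_IU\sqrt{\rho_*}\,\big((\nu')^2+\nu^2\big)<\infty.
\end{equation}
By \eqref{ptwise} and \eqref{jp}, the contribution to \eqref{pos} from outside a large compact subset of $I$ is bounded below by an arbitrarily small multiple of $-\eps^2\Lambda^3$. Weak lower semicontinuity now shows that $F\leq0$, where
\begin{align*}
F:={}&\int_IU\Big(\frac32\sqrt{\rho_*}(\nu')^2+\nu'j_*-\nu j_*'+\frac{j_*^2}{2\sqrt{\rho_*}}\Big)\\
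&+\int_IU\sqrt{\rho_*}\Big(-y\nu\nu'+\Big(\frac14+\frac\gamma2-\frac34k-\frac34(1-b)+\frac38y^2\Big)\nu^2\Big).
\end{align*}

\subsection{Positivity of the form}

We obtain a contradiction by showing that $F>0$. At distance $t$ from an endpoint of $I$, the weight $U\sqrt{\rho_*}$ is comparable to $t^\alpha$ with $\alpha\in\{\frac12,\frac32\}$, and \eqref{nu} bounds $\nu^2$ by a multiple of $1+t^{1-\alpha}$. So the integrations by parts below have no boundary terms.

From $y\rho_*'/\rho_*=k+1-b$ and $y'=2k+1-b-y^2$ we compute
\begin{equation}\label{Upp}
-\frac{U''}U=\gamma+\frac{1-b}2+k+y\Big(\frac{\chi_0'}{\chi_0}-\frac34y\Big).
\end{equation}
After integrating the term $-y\nu\nu'$ by parts, the same relations turn the second line of $F$ into
$$\frac14\int_I(bU-2U'')\sqrt{\rho_*}\,\nu^2.$$
By \eqref{W}, $|k|\leq\frac{11}{10}(1-b)$ and $|y|\leq\frac{11}{10}(1-b)|M/2-m|$. The functions $y$ and $\chi_0'/\chi_0$ have the same sign, and $|\chi_0'/\chi_0|\geq\gamma|M/2-m|$. Since $1-b\leq9/25$, the last term of \eqref{Upp} is non-negative, and
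$$-U''/U\geq\gamma-\tfrac35(1-b)\geq\tfrac{16}{25}b.$$

After an affine change of variable, and multiplication of $\nu$ by a non-zero constant and of $F$ by a positive one, we may thus assume that $I=(0,\pi)$, that $U>0$ and $U''\leq-\frac{16}{25}U$ there, and that
$$F=\int_0^\pi U\Big(\frac32S^{1/2}(\nu')^2+\nu'S^2-\nu(S^2)'+\frac12S^{7/2}\Big)+\frac{U-2U''}4S^{1/2}\nu^2,$$
where $S:=\sin m$. Let $\beta:=U'/U$. We add the exact derivative $\frac25(U\nu S^2)'$ to the integrand and complete the squares in $\nu'$ and $\nu$:
\begin{align*}
F&\geq\int_0^\pi U\Big(\frac32S^{1/2}(\nu')^2+\frac75S^2\nu'+\frac12S^{7/2}+\frac{57}{100}S^{1/2}\nu^2-\frac25S^2(3\cot m-\beta)\nu\Big)\\
&\geq\int_0^\pi US^{7/2}\Big(\frac{13}{75}-\frac4{57}(3\cot m-\beta)^2\Big).
\end{align*}
Let $\langle\cdot\rangle$ be the average with respect to $US^{7/2}\,dm$, and put $g:=\langle-U''/U\rangle\geq16/25$. Integrating $(U'S^{7/2})'$ and $(US^{5/2}\cos m)'$ gives
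$$\langle\beta\cot m\rangle=\tfrac27g,\qquad\langle\cot^2m\rangle=\tfrac25\big(1-\tfrac27g\big).$$
Since $\beta$ is finite on $(0,\pi)$ and $\beta'\leq-\frac{16}{25}-\beta^2$, comparison gives $|\beta|\leq\frac45\cot(\frac45t)$, where $t:=\min(m,\pi-m)$. The function $\sin^{-2}t-t^{-2}$ has non-negative Taylor coefficients and constant term $1/3$, so $\frac{16}{25}\sin^{-2}(\frac45t)\leq\sin^{-2}t-\frac3{25}$. Hence $\beta^2\leq\cot^2m+\frac6{25}$, and
$$\langle(3\cot m-\beta)^2\rangle\leq10\langle\cot^2m\rangle-\frac{12}7g+\frac6{25}=\frac{106}{25}-\frac{20}7g\leq\frac{422}{175}.$$
As
$$\frac{13}{75}-\frac4{57}\cdot\frac{422}{175}=\frac{41}{9975}>0,$$
we have $F>0$. This proves Proposition \ref{mono}.

\section{Proof of the rigidity theorem}

Let $u$ be as in Theorem \ref{rigid}, rescaled so that $2E(u)=-\kappa M(u)$. Then $M\leq\frac54M(Q)$. We show first that for each fixed $\eta>0$ the case $M\geq\pi+2\eta$ is impossible when $\eps$ is small. We then show that for some $\eta>0$ and all small $\eps$, the bound $M\leq\pi+2\eta$ forces $u$ to be a soliton. Together these prove the theorem.

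\subsection{Mass bounded away from $\pi$}

For $0<\theta<\eps/2$, let $\chi_\theta$ be $\chi_0$ times a smooth cutoff which is $0$ for $m_*\leq\theta$ and $1$ for $m_*\geq2\theta$. Then
$$\chi_\theta''=-\gamma\chi_\theta+O(\theta^{-1})1_{m_*\leq2\theta}.$$
For $m\leq2\theta$ put $T_m:=\int_0^m\ell^2$. We have $\rho^2\leq4mT_m$, hence $T_m/2\leq e\lesssim T_m+m$; also $\tau\gtrsim e$. Therefore
$$w\lesssim mT_m^{1/2}\ell^2+(T_m+m)^{3/2}.$$
The same holds at the other end. For an admissible $H^3$ solution with $M\geq\pi+\eta$, Lemma \ref{identity}, Proposition \ref{mono} and the bound $\Lambda\gtrsim\eps$ now give
\begin{equation}\label{growth}
\Big[\int_\R\chi_\theta(m)\Psi\,dx\Big]_{t=0}^{t=T}\geq c_1T-C\int_0^T\Big(\theta+\int_{m_*\leq2\theta}u_x^2\,dx\Big)^{3/2}dt,
\end{equation}
where $c_1>0$ depends only on $\eta$ and $\eps$.

Approximate $u$ in $C^0_tH^1_x([0,T]\times\R)$ by $H^3$ solutions, rescaled so as to be admissible, and pass to the limit with $\theta$ fixed. By \eqref{psib}, the left side of \eqref{growth} is in the limit at most a constant depending on $\eps$ and $\sup_t\|u(t)\|_{H^1}$ times $\sup_t\int_\R m_*\,dx$. This is finite because $u$ is localised, and it does not depend on $T$ or $\theta$. As $\theta\to0$, the error term in \eqref{growth} vanishes by dominated convergence. So $c_1T$ is bounded independently of $T$, which is absurd.

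\subsection{Mass close to $\pi$}

We use the linear Liouville theorem of Martel and Merle \cite{mm-liouville}. In our normalisation, let $\mathcal L:=-\partial_{yy}+1-\frac{15}4Q_*^4$. Suppose that $v\in C^0_tH^1_y\cap L^\infty_tH^1_y(\R\times\R)$ decays exponentially in $y$, uniformly in $t$, and solves
\begin{equation}\label{lin}
v_t=(\mathcal Lv)_y+\alpha_1(t)\big(\tfrac12Q_*+yQ_*'\big)+\alpha_2(t)Q_*'
\end{equation}
with $\alpha_1,\alpha_2$ bounded and continuous. The theorem states that if $v(t)$ is orthogonal to $Q_*^3$ and $Q_*'$ for all $t$, then $v=0$.

Suppose for contradiction that there is a sequence of localised admissible solutions which are not solitons, with $\eps\to0$ and $M\to\pi$. In this subsection $o(1)$ refers to this sequence, and is uniform in time.

We begin by showing that the scale is almost constant. Choose $\lambda(t)$ so that $\tilde u(t):=\lambda^{2/(p-1)}u(t,\lambda\,\cdot)$ has $P(\tilde u)=P(Q)$. As $P(u)\geq4\kappa M$, we have $\lambda\lesssim1/\eps$. Hence $M(\tilde u)=\lambda^{\eps/(p-1)}M\leq\pi+o(1)$ and $E(\tilde u)\leq0$. So $\tilde u$ is bounded in $H^1$, and is asymptotically extremal for the critical Gagliardo--Nirenberg inequality. By the variational characterisation of $Q_*$ (see \cite{weinstein}, \cite{merle}), $\tilde u(t)$ is within $o(1)$ in $H^1$ of a translate of $\pm Q_*$. The sign is constant by continuity, and we take it to be $+$.

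Rescale $u$ so that $\sup_t\lambda(t)=1$. Its mass is still $\pi+o(1)$, so $\lambda(t)^\eps=1+o(1)$ and
\begin{equation}\label{shape}
\big\|u(t)-\lambda(t)^{-1/2}Q_*\big((\cdot-x(t))/\lambda(t)\big)\big\|_2=o(1)
\end{equation}
for some $x(t)$. Lemma \ref{massmono} now applies with $\sigma=1$ and an absolute $R$, and $X(t)=x(t)+O(1)$. Use \eqref{am} with $z(t_2)=X(t_2)+r$, and let $t_1\to-\infty$. Then $z(t_1)-X(t_1)\to\infty$, so the integral at time $t_1$ tends to zero, since $u$ is localised. Applying the same argument to the solution $u(-t,-x)$, we obtain
$$\int_{|x-x(t)|>r}u(t)^2\,dx\lesssim e^{-r/L}$$
with absolute constants. Together with \eqref{shape} this gives $\int u(t)\,dx=\lambda(t)^{1/2}\int Q_*+o(1)$. But $\int u\,dx$ is conserved, so $\lambda(t)=1+o(1)$.

By the implicit function theorem we can now write
$$u(t,x(t)+y)=Q_{c(t)}(y)+v(t,y),\qquad v(t)\perp Q_*^3,\ Q_*',$$
with $c(t)=1+o(1)$ and $\|v(t)\|_{H^1}=o(1)$. Let $\omega:=\sup_t\|v(t)\|_2$, which is positive as $u$ is not a soliton. With $f(u):=-\mu|u|^{p-1}u$ we have
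$$v_t=-\big(v_{yy}-\dot xv+f(Q_c+v)-f(Q_c)\big)_y+(\dot x-c)Q_c'-\dot c\,\partial_cQ_c,$$
and the orthogonality conditions give $|\dot c|+|\dot x-c|\lesssim\omega$.

For $t\leq t_0$ and $r\geq0$ let $\psi:=\psi_4(y-r-\frac12(t_0-t))$. We multiply the equation by $2v\psi$ and integrate by parts. Since $\dot x=1+o(1)$, $\psi_{yyy}\leq\psi_y/16$ and $\|v\|_\infty=o(1)$, the terms in $\int v^2\psi_y$ which contain no factor of $Q_c$ have a negative sum. Thus
$$\partial_t\int v^2\psi+3\int v_y^2\psi_y\leq C\int e^{-|y|/2}(v^2+\omega|v|)\psi\lesssim\omega^2e^{-r/4-(t_0-t)/8}.$$
We integrate from $t=-\infty$, again using that $u$ is localised, and repeat the argument for $u(-t,-x)$. Summing over integer $r$ for the second bound, we get
\begin{equation}\label{vb}
\int_{|y|>r}v(t_0)^2\,dy\lesssim\omega^2e^{-r/4},\qquad\int_{t_0-1}^{t_0}\|v_y(t)\|_2^2\,dt\lesssim\omega^2.
\end{equation}
Pick $t_1\in[t_0-1,t_0]$ with $\|v(t_1)\|_{H^1}\lesssim\omega$. The conserved quantity $2E+c(t_1)M$ is critical at $Q_{c(t_1)}$, and $|c(t_0)-c(t_1)|\lesssim\omega$. Expanding it about $Q_{c(t_1)}$ at the times $t_1$ and $t_0$ gives $\|v(t_0)\|_{H^1}\lesssim\omega$.

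Translate time so that $\|v(0)\|_2\geq\omega/2$. By the $H^1$ bound, \eqref{vb} and the equation, a subsequence of $v/\omega$ converges in $C^0_tL^2_y$, locally in time, to a non-zero solution of \eqref{lin}. The limit is bounded in $H^1$ and obeys the orthogonality conditions, which make $\alpha_1,\alpha_2$ bounded and continuous. It decays exponentially by interpolation with \eqref{vb}, and it is continuous in $H^1$ by the well-posedness of \eqref{lin}. This contradicts the linear Liouville theorem, and Theorem \ref{rigid} follows.

\section{Proof of asymptotic stability}

We now prove Theorem \ref{main}. The exponent $p$ is fixed, and constants $C$ may depend on $p$ and $u$. Rescale so that $c(u_0)=1$. Then $\mathcal S:=2E+\kappa M$ vanishes on $u$, we have $M(u)\leq\frac54M(Q)\leq4$, and $P(u(t))\geq4\kappa M(u)\geq\eps$.

There is an $R$ such that at every time some interval of length $R$ carries mass at least $3$. Indeed, take any sequence of times $t_n$, and apply the profile decomposition in $H^1$ (see \cite{hk}) to $u(t_n)$. Since $P\geq\eps$, some profile is non-zero. The sum of $\mathcal S$ over the profiles is at most $\mathcal S(u)=0$. By \eqref{coer}, some profile has mass at least $M(Q)>3$, which gives the claim. Let $X(t)$ and $L$ be given by Lemma \ref{massmono}.

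Using \eqref{am} with $t_1=0$ and $z(t_2)=X(t_2)+r$, we find
\begin{equation}\label{right}
\limsup_{t\to+\infty}\int_{x>X(t)+r}u(t)^2\,dx\leq Ce^{-r/L}.
\end{equation}
Next put
$$M_r(t):=\int u(t)^2\psi_L(x-X(t)+r)\,dx,\qquad M_\infty:=\sup_r\limsup_{t\to+\infty}M_r(t).$$
With $z(t):=X(t_1)-r+\frac13(X(t)-X(t_1))$, \eqref{am} gives
\begin{equation}\label{left}
\int u(t)^2\psi_L(x-z(t))\,dx\leq M_r(t_1)+Ce^{-r/L}\qquad(t\geq t_1).
\end{equation}
Since $X(t)-z(t)\to\infty$, it follows that
\begin{equation}\label{lower}
M_r(t_1)\geq M_\infty-Ce^{-r/L}\qquad\hbox{for all }t_1\hbox{ and }r>0.
\end{equation}

Let $t_n\to+\infty$. By weak continuity of the flow, along a subsequence there is a solution $u_\infty$ such that $u(t_n+t,X(t_n)+\cdot)\rightharpoonup u_\infty(t)$ in $H^1$ for every $t$. As $X$ is Lipschitz, we may also assume that $X(t_n+t)-X(t_n)$ converges for every $t$. By \eqref{right}, \eqref{lower} and the definition of $M_\infty$, the solution $u_\infty$ is localised and has mass exactly $M_\infty$. Moreover $M_\infty\geq3$.

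The difference $u(t_n,X(t_n)+\cdot)-u_\infty(0)$ has limiting mass at most $1$, so $\mathcal S$ is eventually non-negative on it by \eqref{coer}. The Brezis--Lieb lemma then gives $\mathcal S(u_\infty)\leq0$. Thus $E(u_\infty)<0$, $c(u_\infty)\geq1$, and
$$\mathcal M(u_\infty)\leq M(u)/M(Q)\leq5/4.$$
By Theorem \ref{rigid}, $u_\infty$ is a soliton. Its speed $c_+\geq1$ is determined by $M(Q_{c_+})=M_\infty$, and so does not depend on the sequence $t_n$.

Every weak limit point of $u(t,X(t)+\cdot)$ is therefore of the form $\pm Q_{c_+}(\cdot-y)$ with $|y|\leq C$. By continuity in time only one sign occurs. So there is a function $x(t)$ with $|x(t)-X(t)|\leq C$ and $u(t,x(t)+\cdot)\rightharpoonup\pm Q_{c_+}$. As the limit solutions move at speed $c_+$, we have
$$\limsup_{t\to+\infty}|X(t+T)-X(t)-c_+T|\leq C$$
for each $T$, with $C$ independent of $T$. Hence $x(t)/t\to c_+$.

Finally, the function $z$ in \eqref{left} obeys $z(t)/t\to c_+/3$. Letting $t$, then $t_1$, then $r$ tend to infinity there, we obtain
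$$\limsup_{t\to+\infty}\int_{x>c_+t/2}u(t)^2\,dx\leq M_\infty=M(Q_{c_+}).$$
Together with the weak convergence, this gives strong convergence in $L^2(\{x>c_+t/2\})$. Convergence in $L^\infty$ follows by interpolation with the $H^1$ bound. This proves Theorem \ref{main}.

\begin{remark}
The computation in Lemma \ref{identity} uses the smallness of $\eps$ only through the positivity of $\tau$. The constant $5/4$ enters in the pointwise bound \eqref{ptwise}, where there is room to spare, and in the positivity of $F$, where our estimate has very little.
\end{remark}

\end{document}
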